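\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Examples}[Theorem]{Examples}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\B}{\mathcal B}
\newcommand{\h}{\mathfrak h}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\jb}{\langle\cdot\rangle}

\begin{document}

\title[Absolutely continuous spectrum on hyperbolic groups]{Absolutely Continuous Spectrum for Multipliers on Hyperbolic Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Green function of a homogeneous tree continues analytically across the spectrum. We show that this requires neither radial symmetry nor a tree. For a self-adjoint convolution operator with exponentially decaying kernel on any word hyperbolic group, the Green function continues analytically across the real line outside a closed set of measure zero. Hence almost every point of the spectrum lies in an open interval of purely absolutely continuous spectrum. We then turn to particular operators. For symmetric random walks the top of the spectrum is an algebraic branch point, and the transition probabilities have a complete asymptotic expansion. The Laplacian on the universal cover of every closed negatively curved manifold has absolutely continuous spectrum.
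\end{abstract}

\maketitle

\section{Introduction}

The following theorem goes back to Aomoto \cite{Ao}; see also \cite{La,Sa}.

\begin{Theorem}\label{free}
Let $T$ be a self-adjoint operator of convolution with a finitely supported function on a free group. Then $z\mapsto\langle(z-T)^{-1}\delta_e,\delta_e\rangle$ is an algebraic function. In particular, it continues analytically across the real line outside a finite set, and off this set the spectrum of $T$ is absolutely continuous.
\end{Theorem}

For the Laplacian of a homogeneous tree the continuation is explicit, and it is reflected in the holomorphy of the spherical functions on a strip around the spectrum. Rano and Sarkar \cite{RS} used this holomorphy to extend to radial multipliers the theorem of Roe and Strichartz \cite{Ro,St}, which recognizes an eigenfunction from the boundedness of its two-sided orbit. Non-radial nearest neighbour operators on trees are studied in \cite{FS,ABS}. These works rely either on radial symmetry or on the fact that finite sets disconnect a tree.

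A general hyperbolic group has neither feature, and much less is known about it. Gou\"ezel and Lalley \cite{GL} and Gou\"ezel \cite{Go} found the leading singularity of the Green function of a symmetric random walk at the edge of the spectrum. Ledrappier and Lim \cite{LL} did the same for universal covers of closed negatively curved manifolds. Their arguments use positivity and real spectral parameters outside the spectrum, and they do not determine the spectral type. Logarithmic regularity of spectral measures is studied in \cite{Bo}. For Hadamard manifolds, absolute continuity is known under special hypotheses such as asymptotic harmonicity \cite{BMP}. To our knowledge it has been open whether a general hyperbolic Cayley graph, or the universal cover of a general closed negatively curved manifold, has any absolutely continuous spectrum at all.

In this article a \emph{multiplier} is a convolution operator on a hyperbolic group whose kernel decays exponentially in the $\ell^2$ sense. The kernel may be operator-valued, and it need not be radial, positive or finitely supported. Our main result, Theorem \ref{main}, says that \emph{the Green function of every self-adjoint multiplier continues analytically across the real line outside a closed set of measure zero}. Off this set the spectrum is purely absolutely continuous with real analytic density, and the density is nonzero at almost every point of the spectrum. Theorem \ref{edge} gives a convergent Puiseux expansion at the top of the spectrum.

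We then specialize. On a torsion-free hyperbolic group the absolutely continuous spectrum of a nontrivial scalar multiplier is the whole spectrum. For symmetric random walks on non-elementary hyperbolic groups, and for the Laplacian on the universal cover of a closed negatively curved manifold, the spectrum is purely absolutely continuous on an interval starting at its edge. Gou\"ezel's local limit theorem becomes the first term of a complete asymptotic expansion. Finally, the continuation provides analytic families of eigenfunctions, which show that the Roe--Strichartz theorem on these groups cannot be pushed from polynomial to exponential growth.

The proof replaces the finite polynomial system behind Theorem \ref{free} by a single quadratic equation in a Banach space. We obtain it from the standard geometric resolvent identity, by cutting each geodesic at its midpoint with a function that is Lipschitz for a visual metric. Because the cut halves distances, the linearized equation is compact. Its solutions therefore form locally a finite-dimensional analytic set, in which the Green function traces a curve. The use of $\ell^2$ sums over spheres to control what happens far from a geodesic is borrowed from \cite{Go}.

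Our conclusion is weaker than that of Theorem \ref{free} in one respect that should be stated plainly. We do not prove that the exceptional null set is finite, and we do not exclude singular continuous spectrum on it.

Section \ref{S2} collects notation and the results we quote. In Section \ref{S3} we estimate the Green function of a multiplier and derive the quadratic equation. The main theorems are proved in Section \ref{S4} and applied to particular multipliers in Section \ref{S5}.

\section{Preliminaries}\label{S2}

\subsection{Generalities}
We write $\C^+$ for the open upper half-plane and $\sigma(T)$ for the spectrum of $T$. The letter $C$ denotes constants which may change from line to line. Throughout, $\Gamma$ is a finitely generated group with identity $e$, word length $|x|$, distance $d(x,y)=|xy^{-1}|$ and spheres $S_n=\{x:|x|=n\}$. We put $\langle x\rangle=1+|x|$.

Fix a separable Hilbert space $\h$; for Cayley graphs one takes $\h=\C$. A \emph{kernel} is a function $f$ on $\Gamma$ whose values are bounded operators on $\h$. We write $|f|$ for the function $x\mapsto\|f(x)\|$ and set
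\[
\|f\|_2^2=\sum_x\|f(x)\|^2,\qquad \|f\|_{\HS}^2=\sum_x\|f(x)\|_{\HS}^2,
\]
\[
f*g(x)=\sum_y f(xy^{-1})g(y),\qquad f^*(x)=f(x^{-1})^* .
\]
Here $\HS$ refers to the Hilbert--Schmidt norm. Note that $|f*g|\le|f|*|g|$. The unit for convolution is denoted by $\delta$. A bounded operator on $\ell^2(\Gamma;\h)$ commuting with right translations has matrix $(f(xy^{-1}))_{x,y}$ for a unique $f$, which we call its kernel.

\subsection{Hyperbolic groups}
Let $(u|v)_o=\frac12(d(u,o)+d(v,o)-d(u,v))$. We assume from now on that $\Gamma$ is hyperbolic: for some $\kappa\ge0$ and all $u,v,w,o$,
\[
(u|w)_o\ge\min\{(u|v)_o,(v|w)_o\}-\kappa .
\]
Only two consequences will be used. The first is the rapid decay inequality of Haagerup, Jolissaint and de la Harpe \cite{Jo,Ha}:
\begin{equation}\label{RD}
\|f*g\|_2\le C\|\jb^2f\|_2\|g\|_2 .
\end{equation}
By inversion the weight may be put on $g$ instead, and by duality
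\begin{equation}\label{RDdual}
\|\jb^{-2}(f*g)\|_2\le C\|f\|_2\|g\|_2 .
\end{equation}
The second is the existence of visual metrics. If $a>0$ and $e^{a\kappa}\le\sqrt2$, then for every $o\in\Gamma$ there is a metric $\varrho_o$ on $\Gamma$ with
\begin{equation}\label{visual}
\tfrac14e^{-a(u|v)_o}\le\varrho_o(u,v)\le e^{-a(u|v)_o}\qquad(u\ne v).
\end{equation}
This is Frink's metrization lemma \cite{Fr}, applied to the quasi-metric equal to $e^{-a(u|v)_o}$ off the diagonal; compare \cite[Chapter 7]{GH}.

\subsection{Spaces of exponential growth}
For $\beta\in\R$, let $\B_\beta$ be the Banach space of kernels with
\[
\|f\|_{(\beta)}=\sup_{n\ge0}\,(1+n)^2e^{-\beta n}\|f1_{S_n}\|_2<\infty .
\]
These spaces increase with $\beta$. Kernels in $\B_0$ are square summable, and square summable kernels lie in $\B_\beta$ for all $\beta>0$.

\begin{Lemma}\label{conv}
Let $0<\gamma<\gamma'$, and let $w$ be a positive sequence with $w(i)\le Ce^{\gamma|i-n|}w(n)$ for all $i,n\ge0$. If $\|f1_{S_n}\|_2\le w(n)$ for all $n$, then
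\[
\|(g*f)1_{S_n}\|_2+\|(f*g)1_{S_n}\|_2\le C\|e^{\gamma'|\cdot|}g\|_2\,w(n).
\]
\end{Lemma}

\begin{proof}
Put $g_j=g1_{S_j}$. On $S_n$, the kernels $g_j*f$ and $f*g_j$ involve only the values of $f$ on the spheres $S_i$ with $|i-n|\le j$. By \eqref{RD}, their norms on $S_n$ are at most $C(1+j)^3e^{\gamma j}\|g_j\|_2\,w(n)$. Sum over $j$.
\end{proof}

\subsection{Cauchy transforms}
Let $\nu$ be a measure on $\R$ with values in a Hilbert space and with finite total variation $\|\nu\|$. For all $\eta,\lambda>0$,
\begin{equation}\label{weak}
\operatorname{Leb}\Big\{E\in\R:\Big\|\int\frac{d\nu(t)}{E+i\eta-t}\Big\|>\lambda\Big\}\le\frac{C\|\nu\|}{\lambda},
\end{equation}
with an absolute constant $C$. This is the Hilbert space valued weak type $(1,1)$ inequality \cite[Chapter II, \S5]{Ste} for the kernels $(t+i\eta)^{-1}$, which satisfy the Calder\'on--Zygmund conditions uniformly in $\eta$.

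\subsection{Analytic curves}\label{curves}
We need two facts about a finite-dimensional complex manifold; see \cite[\S\S5--6]{Ch}. First, the common zeros of an arbitrary family of holomorphic functions form an analytic set. Second, the union of the one-dimensional irreducible components of an analytic set is closed, and near any of its points $p$ it is a finite union of branches. Each branch is the image of a disc under a holomorphic map which sends $0$ to $p$ and is a homeomorphism onto its image.

\section{Multiplier Operators on Hyperbolic Groups}\label{S3}

A \emph{multiplier} is an operator $Tf=P*f$ on $\ell^2(\Gamma;\h)$ whose kernel satisfies
\[
\|e^{c|\cdot|}P\|_{\HS}<\infty\quad\text{for some }c>0 .
\]
It is bounded by \eqref{RD}. \emph{All multipliers below are self-adjoint}, that is, $P^*=P$. We fix $b>0$, as small as we please, with
\[
3b\le c,\qquad e^{4b\kappa}\le\sqrt2 .
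\]
By Lemma \ref{conv}, convolution with $P$ on either side is bounded on $\B_\beta$ for $|\beta|\le b$. The \emph{Green function} $G_z$ is the kernel of $(z-T)^{-1}$, and $\Pi$ denotes the spectral resolution of $T$. The point $z=0$ is special when $\dim\h=\infty$, and we leave it aside throughout.

\begin{Examples}\label{ex}
(i) Every finitely supported function $P=P^*$ on $\Gamma$ defines a multiplier.

(ii) A homogeneous tree of degree $q+1$ is a Cayley graph of the free product of $q+1$ groups of order two. The multipliers of \cite{RS} have radial kernels which are $O(q^{-|x|/p})$ with $p<2$, so the self-adjoint ones are multipliers in our sense.

(iii) Suppose that $\Gamma$ acts on a locally finite graph $X$ with finite stabilizers and with $N$ orbits of vertices. Then $\ell^2(X)$ embeds equivariantly in $\ell^2(\Gamma;\C^N)$. The Laplacian of $X$, extended by zero on the orthogonal complement, is a multiplier. This covers the regular tessellations of the hyperbolic plane.
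\end{Examples}

\begin{Proposition}\label{compact}
For $0\le\beta<b$, the map $h\mapsto P*h*P$ is compact from $\B_\beta$ to $\B_b$.
\end{Proposition}

\begin{proof}
In the norm $\|e^{3b|\cdot|}\,\cdot\,\|_2$, the kernel $P$ is a limit of finitely supported kernels with values of finite rank. By Lemma \ref{conv} we may assume that $P$ is such a kernel. Then the map, followed by restriction to the ball of radius $N$, has finite rank. Restriction to the complement of this ball has norm at most $e^{-(b-\beta)N}$ from $\B_\beta$ to $\B_b$.
\end{proof}

The next proposition is the Combes--Thomas estimate \cite{CT} in our setting.

\begin{Proposition}\label{decay}
The map $z\mapsto G_z\in\B_b$ is holomorphic outside $\sigma(T)\cup\{0\}$. For each such $z$ there is $\gamma\in(0,b]$ with $G_z\in\B_{-\gamma}$.
\end{Proposition}

\begin{proof}
We have $G_z=z^{-1}\delta+z^{-1}(z-T)^{-1}P$, where the resolvent acts on the columns $P(\cdot)v$, $v\in\h$. The last term is holomorphic in the norm $\|\cdot\|_{\HS}$, which gives the first assertion.

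Let $\omega(x)=\exp(2\gamma\min\{|x|,N\})$. By \eqref{RD},
\[
\|\omega T\omega^{-1}-T\|\le C\|\jb^2(e^{2\gamma|\cdot|}-1)P\|_2 ,
\]
and the right side tends to $0$ with $\gamma$. So for small $\gamma$ the operators $\omega(z-T)^{-1}\omega^{-1}$ are bounded uniformly in $N$. Hence $\|\omega(z-T)^{-1}P\|_{\HS}\le C\|\omega P\|_{\HS}$. Let $N\to\infty$.
\end{proof}

We now estimate $G_z$ as $z$ approaches the spectrum. For a Borel set $J\subset\R$ let $P_J$ be the kernel of $\Pi(J)T$, and put $m(J)=\|P_J\|_{\HS}^2$. Then $m$ is a finite positive measure on $\sigma(T)$, and
\begin{equation}\label{moments}
\int t^n\,dm(t)=\operatorname{tr}P^{*(n+2)}(e)\qquad(n\ge0),
\end{equation}
where $P^{*n}$ is the $n$-th convolution power. The use of \eqref{weak} in the next proof is familiar from trace class scattering theory \cite{BE}.

\begin{Proposition}\label{apriori}
For every $\beta>0$, the inequality
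\[
\liminf_{\eta\downarrow0}\|G_{E+i\eta}\|_{(\beta)}<\infty
\]
holds for almost every real $E$. It also holds for every $E\neq0$ with $\int|E-t|^{-1}dm(t)<\infty$.
\end{Proposition}

\begin{proof}
Let $\mathcal K$ be the Hilbert space of kernels with norm $\|\jb^{-2}f\|_{\HS}$. It embeds continuously in $\B_\beta$. Let $\nu(J)$ be the kernel of $T\Pi(J)T$. Since $\Pi(J)$ is a projection commuting with $T$, we have $\nu(J)=P_J*P_J$. Applying \eqref{RDdual} to the function $x\mapsto\|P_J(x)\|_{\HS}$, we get
\[
\|\nu(J)\|_{\mathcal K}\le C\,m(J).
\]
Thus $\nu$ is a $\mathcal K$-valued measure whose variation is dominated by $Cm$. By the spectral theorem,
\[
G_z=z^{-1}\delta+z^{-2}P+z^{-2}\int\frac{d\nu(t)}{z-t}.
\]
The second assertion follows at once. For the first, apply \eqref{weak} with $\eta=1/j$. By Fatou's lemma, the set of $E$ at which the lower limit, as $j\to\infty$, of the $\mathcal K$-norm of the integral exceeds $\lambda$ has measure at most $C/\lambda$. Let $\lambda\to\infty$.
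\end{proof}

We come to the quadratic equation. For each $x\ne e$ choose a point $o=o(x)$ on a geodesic from $e$ to $x$ with $|o|=\lfloor|x|/2\rfloor$. Let $\varrho_o$ be as in \eqref{visual} with $a=4b$, and define
\[
\chi_x(u)=\varrho_o(u,e)/\varrho_o(x,e).
\]
Since $(x|e)_o=0$, the denominator is at least $1/4$. So $\chi_x$ is bounded, $\chi_x(x)=1$, $\chi_x(e)=0$, and
\begin{equation}\label{chi}
|\chi_x(u)-\chi_x(v)|\le4e^{-4b(u|v)_o}=4e^{-2bd(u,o)}\,e^{2bd(u,v)}\,e^{-2bd(v,o)} .
\end{equation}
For kernels $f,g$ we set $\Phi(f,g)(e)=0$ and
\[
\Phi(f,g)(x)=\sum_{u,v\in\Gamma}\big(\chi_x(u)-\chi_x(v)\big)\,f(xu^{-1})\,P(uv^{-1})\,g(v)\qquad(x\ne e).
\]

\begin{Proposition}\label{quadratic}
{\rm(a)} Let $\beta,\gamma\in[-b,b]$, $f\in\B_\beta$ and $g\in\B_\gamma$. Then the series above converges absolutely, and
\[
\|\Phi(f,g)\|_{((\beta+\gamma)/2)}\le C\|f\|_{(\beta)}\|g\|_{(\gamma)} .
\]
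{\rm(b)} If $z\notin\sigma(T)\cup\{0\}$, then $G_z=\Phi(G_z,G_z)+G_z(e)\delta$.
\end{Proposition}

\begin{proof}
(a) Fix $n\ge1$ and put
\[
\theta_n(y)=e^{-2b\,|\,|y|-n/2\,|},\qquad \widetilde P=e^{2b|\cdot|}|P| .
\]
If $|x|=n$, then $d(x,o)$ and $d(e,o)$ differ from $n/2$ by at most $1/2$. The triangle inequality gives
\[
d(u,o)\ge\big|\,|xu^{-1}|-\tfrac n2\big|-\tfrac12,\qquad d(v,o)\ge\big|\,|v|-\tfrac n2\big|-\tfrac12 .
\]
By \eqref{chi}, the sum of the norms of the terms of $\Phi(f,g)(x)$ is at most
\[
C\,\big((\theta_n|f|)*\widetilde P*(\theta_n|g|)\big)(x).
\]
This majorant no longer involves the point $o(x)$. Since $\jb^2\widetilde P\in\ell^2$, two applications of \eqref{RD} yield
\[
\|\Phi(f,g)1_{S_n}\|_2\le C\|\jb^2\theta_nf\|_2\,\|\theta_ng\|_2 .
\]
Splitting into spheres and using $|\beta|,|\gamma|\le b$, we find
\begin{align*}
\|\jb^2\theta_nf\|_2&\le\|f\|_{(\beta)}\sum_{j\ge0}e^{-2b|j-n/2|}e^{\beta j}\le C\|f\|_{(\beta)}e^{\beta n/2},\\
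\|\theta_ng\|_2&\le\|g\|_{(\gamma)}\sum_{j\ge0}\frac{e^{-2b|j-n/2|}e^{\gamma j}}{(1+j)^2}\le C\|g\|_{(\gamma)}\frac{e^{\gamma n/2}}{(1+n)^2}.
\end{align*}
In the last step we used $1+n/2\le(1+j)(1+|j-n/2|)$. Multiplying the two bounds proves (a).

(b) Let $R=(z-T)^{-1}$ and regard $\chi_x$ as a bounded multiplication operator. Then
\[
\chi_xR-R\chi_x=R(\chi_xT-T\chi_x)R .
\]
The $(x,e)$ entry of the left side is $(\chi_x(x)-\chi_x(e))G_z(x)=G_z(x)$. The same entry of the right side is $\Phi(G_z,G_z)(x)$.
\end{proof}

\section{Continuation of the Green function}\label{S4}

Our first theorem says that the Green function has at worst an algebraic branch point wherever it does not tend to infinity.

\begin{Theorem}\label{puiseux}
Let $T$ be a multiplier on a hyperbolic group, let $E\in\R\setminus\{0\}$ and let $0<\beta<b$. Suppose that $\|G_{z_j}\|_{(\beta)}$ is bounded along some sequence $z_j\to E$ in $\C^+$. Then there are $k\in\N$, $r>0$ and a holomorphic map $F:\{|\zeta|<r\}\to\B_b$ such that
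\[
G_{E+\zeta^k}=F(\zeta)\qquad\text{for }0<|\zeta|<r,\quad0<\arg\zeta<\pi/k .
\]
\end{Theorem}

\begin{proof}
Put $Q(f)=\Phi(f,f)+f(e)\delta$. By Proposition \ref{quadratic}(a), $Q$ is a continuous polynomial map of $\B_b$ into itself. Let $V$ be the set of $(z,f)\in(\C\setminus\{0\})\times\B_b$ satisfying
\begin{equation}\label{system}
zf-P*f=\delta,\qquad zf-f*P=\delta,\qquad f=Q(f).
\end{equation}
By Propositions \ref{decay} and \ref{quadratic}(b), $(z,G_z)\in V$ for all $z\in\C^+$. The first two equations in \eqref{system} imply
\begin{equation}\label{twosided}
z^2f=z\delta+P+P*f*P .
\end{equation}
The derivative of $Q$ at $g$ is
\[
L_gh=\Phi(g,h)+\Phi(h,g)+h(e)\delta .
\]
If $g\in\B_\beta$, then $L_g$ maps $\B_b$ boundedly into the smaller space $\B_{(\beta+b)/2}$. By Proposition \ref{compact},
\begin{equation}\label{cpt}
h\mapsto P*(L_gh)*P\quad\text{is compact on }\B_b\text{ whenever }g\in\B_\beta .
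\end{equation}

\medskip\noindent\textbf{Step 1:} We show that, for $w\in\C^+$, the set $V$ coincides near $(w,G_w)$ with the graph of $z\mapsto G_z$.

Otherwise there are points $(w_j,f_j)\in V$ tending to $(w,G_w)$ with $f_j\ne G_{w_j}$. Put
\[
h_j=(f_j-G_{w_j})/\|f_j-G_{w_j}\|_{(b)} .
\]
Subtracting the equations \eqref{system} and \eqref{twosided} for the two solutions, we obtain
\[
P*h_j=w_jh_j,\qquad P*h_j*P=w_j^2h_j,
\]
\[
h_j=\Phi(G_{w_j},h_j)+\Phi(h_j,f_j)+h_j(e)\delta=L_{G_w}h_j+o(1)\quad\text{in }\B_b .
\]
Hence $h_j=w^{-2}P*(L_{G_w}h_j)*P+o(1)$. By \eqref{cpt}, a subsequence converges in $\B_b$. Its limit $h$ has norm one and satisfies
\[
P*h=wh,\qquad h=L_{G_w}h .
\]
By Proposition \ref{decay}, $G_w\in\B_{-\gamma}$ for some $\gamma\in(0,b]$. If $h\in\B_\alpha$ with $|\alpha|\le b$, then the equation $h=L_{G_w}h$ and Proposition \ref{quadratic}(a) give $h\in\B_{(\alpha-\gamma)/2}$. Starting from $\alpha=b$, the successive exponents tend to $-\gamma$, so they are eventually negative. Thus $h$ is square summable. For each $v\in\h$ the function $h(\cdot)v\in\ell^2(\Gamma;\h)$ is annihilated by $w-T$, and so it vanishes. This contradicts $\|h\|_{(b)}=1$.

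\medskip\noindent\textbf{Step 2:} We find a limit point above $E$ near which $V$ is a finite-dimensional analytic set.

By the hypothesis, \eqref{twosided} and Proposition \ref{compact}, we may pass to a subsequence such that $G_{z_j}\to g$ in $\B_b$. Then $(E,g)\in V$. Moreover $g\in\B_\beta$, since the bound in $\B_\beta$ passes to the limit on each sphere.

The polynomial map
\[
\Theta(z,f)=z^2f-z\delta-P-P*Q(f)*P
\]
vanishes on $V$. By \eqref{cpt}, its derivative $D$ in $f$ at $(E,g)$ is $E^2I$ minus a compact operator. So $D$ has finite-dimensional kernel $\mathcal N$ and closed range of finite codimension. Write $\B_b=\mathcal N\oplus\B'$ with $\B'$ closed, and let $\pi$ be a bounded projection onto the range of $D$. Then $\pi D$ is an isomorphism of $\B'$ onto this range. By the holomorphic implicit function theorem, the equation $\pi\Theta(z,f)=0$ determines, near $(E,g)$, the $\B'$-component of $f$ as a holomorphic function of $z$ and of the $\mathcal N$-component. Its solutions therefore form a finite-dimensional complex manifold $\mathcal M$, which contains $V$ near $(E,g)$.

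Composing the equations \eqref{system} with continuous linear functionals, we see that $V\cap\mathcal M$ is the common zero set of a family of holomorphic functions on $\mathcal M$. By Subsection \ref{curves}, it is an analytic set.

\medskip\noindent\textbf{Step 3:} We parametrize the branch that carries the Green function.

For large $j$ the point $p_j=(z_j,G_{z_j})$ lies in $V\cap\mathcal M$, and by Step 1 this set is a smooth curve near $p_j$. So $p_j$ lies on a one-dimensional irreducible component. Since $p_j\to(E,g)$, one of the finitely many branches through $(E,g)$ described in Subsection \ref{curves} contains infinitely many $p_j$. Along a subsequence, we thus have a holomorphic map $\zeta\mapsto(Z(\zeta),F(\zeta))$ from a disc into $V$, and points $\zeta_j\to0$, with
\[
(Z(0),F(0))=(E,g),\qquad(Z(\zeta_j),F(\zeta_j))=p_j .
\]
The function $Z$ is not constant, because $z_j\ne E$. After a holomorphic change of parameter we may assume that $Z(\zeta)=E+\zeta^k$ on a disc $|\zeta|<r$.

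Fix $j$ with $|\zeta_j|<r$. Multiplying the parameter by a $k$-th root of unity, we may also assume that $0<\arg\zeta_j<\pi/k$. By Step 1, $F(\zeta)=G_{E+\zeta^k}$ for $\zeta$ near $\zeta_j$. Both sides are holomorphic in the sector $0<|\zeta|<r$, $0<\arg\zeta<\pi/k$, so they agree throughout it.
\end{proof}

\begin{Theorem}\label{main}
Let $T$ be a multiplier on a hyperbolic group. There is a closed set $\mathcal E\subset\sigma(T)\cup\{0\}$ of Lebesgue measure zero with the following properties.
\begin{enumerate}
\item[(a)] The map $z\mapsto G_z\in\B_b$ continues holomorphically from $\C^+$ across $\R\setminus\mathcal E$.
\item[(b)] The spectrum of $T$ in $\R\setminus\mathcal E$ is purely absolutely continuous. More precisely, there is a holomorphic map $z\mapsto\phi_z\in\B_b$ on a complex neighbourhood of $\R\setminus\mathcal E$ such that $P*\phi_z=z\phi_z$, and such that $\Pi(J)$ has kernel $\int_J\phi_t\,dt$ for every Borel set $J$ relatively compact in $\R\setminus\mathcal E$.
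\item[(c)] Each component of $\R\setminus\mathcal E$ is either disjoint from $\sigma(T)$ or contained in it. In the second case, $\phi_t(e)$ is a nonzero positive operator for all $t$ in the component outside a discrete subset.
\end{enumerate}
In particular, the absolutely continuous part of $\Pi$ has the same null sets as Lebesgue measure on $\sigma(T)$.
\end{Theorem}

\begin{proof}
Let $\mathcal E$ consist of $0$ and of the real points across which $G_z$ does not continue holomorphically with values in $\B_b$. This is a closed subset of $\sigma(T)\cup\{0\}$, and (a) holds. By Proposition \ref{apriori}, Theorem \ref{puiseux} applies at almost every $E$. At such a point, the formula $G_z=F((z-E)^{1/k})$ continues $G_z$ across a punctured real neighbourhood of $E$. So almost every real number is either outside $\mathcal E$ or an isolated point of $\mathcal E$. There are only countably many isolated points, and hence $\mathcal E$ is a null set.

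Let $G_z^+$ be the continuation in (a), and define
\begin{equation}\label{phi}
\phi_z=\frac1{2\pi i}\big((G^+_{\bar z})^*-G^+_z\big).
\end{equation}
Since $G_{\bar z}^*=G_z$ off the real line, the first term is the continuation of $G_z$ from the lower half-plane. Both terms solve $zf-P*f=\delta$, by analytic continuation. So $P*\phi_z=z\phi_z$.

If $\xi\in\ell^2(\Gamma;\h)$ is finitely supported, then $\langle(z-T)^{-1}\xi,\xi\rangle$ involves finitely many values of $G_z$. It is therefore continuous up to $\R\setminus\mathcal E$. By the Stieltjes inversion formula, the spectral measure of $\xi$ is absolutely continuous there, with density $\langle\phi_t*\xi,\xi\rangle\ge0$. Such $\xi$ are dense, and (b) follows.

We have also shown that $\phi_t$ is a positive definite kernel. Hence $\phi_t(e)\ge0$, and $\phi_t(e)=0$ only if $\phi_t=0$. Let $I$ be a component of $\R\setminus\mathcal E$. If $\phi_t$ vanishes identically on $I$, then $\Pi(I)=0$ and $I$ misses $\sigma(T)$. Otherwise its zeros in $I$ are isolated. Then $\Pi(J)\ne0$ for every $J\subset I$ of positive measure, and so $I\subset\sigma(T)$. This proves (c) and the last assertion.
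\end{proof}

\begin{Corollary}\label{torsionfree}
Let $\Gamma$ be a torsion-free hyperbolic group, let $\h=\C$, and let $T$ be a multiplier which is not a multiple of the identity. Then $\sigma(T)$ is a nondegenerate interval, and it equals the absolutely continuous spectrum of $T$.
\end{Corollary}

\begin{proof}
By \eqref{RD}, $T$ lies in the reduced $C^*$-algebra of $\Gamma$. This algebra has no projections other than $0$ and $1$ \cite{MY,Pu}. So $\sigma(T)$ is connected, and it is not a point. Now apply Theorem \ref{main}.
\end{proof}

An almost everywhere statement gives no information at a prescribed point. The following theorem treats the top of the spectrum.

\begin{Theorem}\label{edge}
Let $T$ be a multiplier on a hyperbolic group with $\rho=\max\sigma(T)>0$, and suppose that $\int(\rho-t)^{-1}dm(t)<\infty$. Then there are $\varepsilon>0$ and $k\in\N$ such that $[\rho-\varepsilon,\rho]\subset\sigma(T)$, the spectrum is purely absolutely continuous on this closed interval, and
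\begin{equation}\label{series}
\phi_t=\sum_{j\ge1}a_j(\rho-t)^{j/k}\qquad(\rho-\varepsilon\le t<\rho).
\end{equation}
The series converges absolutely and uniformly in $\B_b$, and the $a_j(e)$ are not all zero.
\end{Theorem}

\begin{proof}
By Proposition \ref{apriori}, Theorem \ref{puiseux} applies at $E=\rho$. So $G_z$ is continuous on a closed upper half-disc centred at $\rho$. As in the last proof, the spectrum is purely absolutely continuous on a neighbourhood of $\rho$, with a continuous density $\phi_t$.

For $t<\rho$ near $\rho$ we have $G_t^+=F(e^{i\pi/k}(\rho-t)^{1/k})$. By \eqref{phi}, $\phi_t$ is a convergent power series in $(\rho-t)^{1/k}$. Its constant term vanishes, because $\phi_t$ is continuous and is zero for $t>\rho$. Since $\rho\in\sigma(T)$, the series for $\phi_t(e)$ is not identically zero. Hence $\phi_t(e)\neq0$ on $[\rho-\varepsilon,\rho)$ for small $\varepsilon$, and this interval lies in $\sigma(T)$.
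\end{proof}

\section{Applications to particular multipliers}\label{S5}

\subsection{Strichartz's theorem}
Strichartz \cite{St} observed that his characterization of bounded eigenfunctions fails on hyperbolic $3$-space, where there are bounded eigenfunctions with non-real eigenvalues. The kernels $\phi_z$ take over the role of the spherical functions and produce such counterexamples for scalar multipliers on every hyperbolic group. Part (a) below is a soft consequence of Proposition \ref{decay}. Part (b), which shows that it is sharp on the exponential scale, uses Theorem \ref{main}.

\begin{Corollary}
Let $\h=\C$ and let $T$ be a multiplier. For $A\in\C\setminus\{0\}$, consider sequences $\{f_j\}_{j\in\Z}$ of functions on $\Gamma$ with $P*f_j=Af_{j+1}$ for all $j$.
\begin{enumerate}
\item[(a)] Suppose that $\|f_j1_{S_n}\|_2\le M(1+n)^N$ for some $M,N\ge0$ and all $j,n$. Then $f_0=g_++g_-$, where $P*g_\pm=\pm|A|g_\pm$.
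\item[(b)] Let $\beta>0$. For almost every $A\in\sigma(T)$ there is such a sequence which is bounded in $\B_\beta$ and for which the conclusion of {\rm(a)} fails.
\end{enumerate}
\end{Corollary}

\begin{proof}
(a) For fixed $A$ and $N$, these sequences form a Banach space $\mathcal Y$, normed by the least $M$. Let $T$ act termwise on $\mathcal Y$. Then $T/A$ is the shift, so $U=T/|A|$ is an invertible isometry. For non-real $z$, Proposition \ref{decay} and Lemma \ref{conv} show that convolution with $G_z$ is bounded on $\mathcal Y$, where it inverts $z-T$. Thus the spectrum of $U$ lies in $\{1,-1\}$. By Gelfand's theorem \cite{Ge}, an invertible isometry with spectrum $\{1\}$ is the identity. So $U^2=I$, and we may take $g_\pm=\frac12(f_0\pm|A|^{-1}P*f_0)$.

(b) Choose $b\le\beta$. By Theorem \ref{main}, almost every $A\in\sigma(T)$ lies outside $\mathcal E$ and satisfies $\phi_A\ne0$. For small $\theta>0$ put $z=Ae^{i\theta}$ and $f_j=e^{ij\theta}\phi_z$. Then $P*f_j=Af_{j+1}$ and $f_0\ne0$, but $P*P*f_0=z^2f_0\ne A^2f_0$.
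\end{proof}

\subsection{The Laplacian of a Cayley graph}
Let $\Gamma$ be non-elementary, and let $\mu$ be a symmetric probability measure whose support generates $\Gamma$. Assume that $\sum_xe^{c|x|}\mu(x)^2<\infty$ for some $c>0$; an exponential moment is enough. The Markov operator $Tf=\mu*f$ is a multiplier, and $I-T$ is the associated Laplacian. We have $\rho=\max\sigma(T)=\|T\|$. Call $\mu$ aperiodic if $\mu^{*l}(e)>0$ for some odd $l$.

\begin{Corollary}\label{walk}
For some $\varepsilon>0$, the interval $[\rho-\varepsilon,\rho]$ consists of purely absolutely continuous spectrum of $T$. If $\mu$ is aperiodic, there are $k\in\N$ and functions $c_j$ on $\Gamma$, with the $c_j(e)$ not all zero, such that for all $x\in\Gamma$ and $N\in\N$,
\[
\mu^{*n}(x)=\rho^n\Big(\sum_{j=1}^{N-1}c_j(x)\,n^{-1-j/k}+O\big(n^{-1-N/k}\big)\Big)\qquad(n\to\infty).
\]
If $\mu$ is also finitely supported, the first nonzero term is of order $n^{-3/2}$.
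\end{Corollary}

\begin{proof}
The group $\Gamma$ is non-amenable. By a theorem of Guivarc'h \cite[Theorem 7.8]{Wo}, this implies $\sum_n\rho^{-n}\mu^{*n}(e)<\infty$. By \eqref{moments} and monotone convergence,
\[
\int\frac{dm(t)}{\rho-t}=\sum_{n\ge0}\rho^{-n-1}\mu^{*(n+2)}(e)<\infty .
\]
So Theorem \ref{edge} applies and gives the first assertion.

Suppose that $\alpha=\mu^{*l}(e)>0$ with $l$ odd. The operator $T^l-\alpha I$ is self-adjoint with nonnegative entries. Its norm is therefore the top of its spectrum, namely $\rho^l-\alpha$. It follows that $-\rho\notin\sigma(T)$. For small $\varepsilon$ we thus have
\[
\mu^{*n}(x)=\int_{\rho-\varepsilon}^{\rho}t^n\phi_t(x)\,dt+O((\rho-\varepsilon)^n).
\]
Insert a partial sum of \eqref{series} with its remainder, and use, for $s\ge0$,
\[
\int_0^\rho t^n(\rho-t)^s\,dt=\rho^{n+1+s}\,\mathrm B(n+1,s+1).
\]
The Beta function here is $n^{-1-s}$ times an asymptotic series in $1/n$ with nonzero constant term. This gives the expansion. The last assertion is Gou\"ezel's theorem \cite{Go} that $\mu^{*n}(x)\sim C(x)\rho^nn^{-3/2}$ with $C(x)>0$.
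\end{proof}

\subsection{The heat operator on a covering manifold}
Let $M$ be a closed connected Riemannian manifold, and let $\widetilde M\to M$ be a connected normal covering whose deck group $\Gamma$ is hyperbolic. The main example is the universal cover of a manifold of negative sectional curvature and dimension at least two. Let $\Delta\ge0$ be the Laplace--Beltrami operator on $L^2(\widetilde M)$, and put $\lambda_0=\min\sigma(\Delta)$.

\begin{Corollary}
Outside a closed set of measure zero, the spectrum of $\Delta$ is purely absolutely continuous. Almost every point of $\sigma(\Delta)$ lies in an open interval contained in $\sigma(\Delta)$ on which the spectrum is purely absolutely continuous. If $M$ is negatively curved and $\widetilde M$ is its universal cover, then for some $\varepsilon>0$ the interval $[\lambda_0,\lambda_0+\varepsilon]$ consists of purely absolutely continuous spectrum.
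\end{Corollary}

\begin{proof}
Let $\Omega$ be a bounded fundamental domain and put $\h=L^2(\Omega)$. Identify $u\in L^2(\widetilde M)$ with the element $x\mapsto u(x^{-1}\,\cdot\,)|_\Omega$ of $\ell^2(\Gamma;\h)$. Deck transformations become right translations, so $T=e^{-\Delta}$ has a kernel $P$.

The heat kernel satisfies $p_1(y,y')\le Ce^{-\operatorname{dist}(y,y')^2/C}$ \cite{CLY}, and the orbit map of $\Gamma$ is a quasi-isometry. Hence $\|P(x)\|_{\HS}\le Ce^{-|x|^2/C}$, and $T$ is a multiplier. The diffeomorphism $\lambda\mapsto e^{-\lambda}$ preserves null sets, so the first two assertions follow from Theorem \ref{main}.

For the last assertion, $\rho=e^{-\lambda_0}$, and \eqref{moments} gives
\[
\int\frac{dm(t)}{\rho-t}=\sum_{n\ge0}e^{(n+1)\lambda_0}\int_\Omega p_{n+2}(y,y)\,dy .
\]
Fix $y_0\in\Omega$. The parabolic Harnack inequality gives $p_s(y,y)\le Cp_{s+1}(y_0,y_0)$ for $y\in\Omega$ and $s\ge1$. By \cite{LL}, $p_s(y_0,y_0)\sim Ce^{-\lambda_0s}s^{-3/2}$ as $s\to\infty$. So the series converges, and Theorem \ref{edge} applies.
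\end{proof}

\begin{Remark}
The set $\mathcal E$ can carry eigenvalues, as averaging over a finite subgroup shows. We do not know whether it can carry singular continuous spectrum. By Theorem \ref{puiseux}, any singular spectrum away from $0$ is confined to the points $E$ at which $\|G_z\|_{(b/2)}\to\infty$ as $z\to E$ in $\C^+$. We expect that $k=2$ can be taken in Corollary \ref{walk} when $\mu$ is finitely supported, but our argument does not determine $k$.
\end{Remark}

\begin{thebibliography}{99}
\bibitem{Ao} K. Aomoto, \emph{Spectral theory on a free group and algebraic curves}, J. Fac. Sci. Univ. Tokyo Sect. IA Math. 31 (1984).
\bibitem{ABS} N. Avni, J. Breuer and B. Simon, \emph{Periodic Jacobi matrices on trees}, Adv. Math. 370 (2020).
\bibitem{BMP} W. Ballmann, M. Mukherjee and P. Polymerakis, \emph{On the spectrum of certain Hadamard manifolds}, SIGMA 19 (2023).
\bibitem{BE} M. Sh. Birman and S. B. \`Entina, \emph{The stationary method in the abstract theory of scattering}, Math. USSR Izv. 1 (1967).
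\bibitem{Bo} C. Bordenave, \emph{Logarithmic regularity of spectral measures on infinite graphs}, arXiv:2606.03006.
\bibitem{CLY} S. Y. Cheng, P. Li and S. T. Yau, \emph{On the upper estimate of the heat kernel of a complete Riemannian manifold}, Amer. J. Math. 103 (1981).
\bibitem{Ch} E. M. Chirka, \emph{Complex Analytic Sets}, Kluwer, 1989.
\bibitem{CT} J. M. Combes and L. Thomas, \emph{Asymptotic behaviour of eigenfunctions for multiparticle Schr\"odinger operators}, Comm. Math. Phys. 34 (1973).
\bibitem{FS} A. Fig\`a-Talamanca and T. Steger, \emph{Harmonic analysis for anisotropic random walks on homogeneous trees}, Mem. Amer. Math. Soc. 110 (1994).
\bibitem{Fr} A. H. Frink, \emph{Distance functions and the metrization problem}, Bull. Amer. Math. Soc. 43 (1937).
\bibitem{Ge} I. Gelfand, \emph{Zur Theorie der Charaktere der Abelschen topologischen Gruppen}, Mat. Sbornik 9 (1941).
\bibitem{GH} \'E. Ghys and P. de la Harpe (eds.), \emph{Sur les groupes hyperboliques d'apr\`es Mikhael Gromov}, Birkh\"auser, 1990.
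\bibitem{Go} S. Gou\"ezel, \emph{Local limit theorem for symmetric random walks in Gromov-hyperbolic groups}, J. Amer. Math. Soc. 27 (2014).
\bibitem{GL} S. Gou\"ezel and S. P. Lalley, \emph{Random walks on co-compact Fuchsian groups}, Ann. Sci. \'Ec. Norm. Sup\'er. 46 (2013).
\bibitem{Ha} P. de la Harpe, \emph{Groupes hyperboliques, alg\`ebres d'op\'erateurs et un th\'eor\`eme de Jolissaint}, C. R. Acad. Sci. Paris 307 (1988).
\bibitem{Jo} P. Jolissaint, \emph{Rapidly decreasing functions in reduced $C^*$-algebras of groups}, Trans. Amer. Math. Soc. 317 (1990).
\bibitem{La} S. P. Lalley, \emph{Finite range random walk on free groups and homogeneous trees}, Ann. Probab. 21 (1993).
\bibitem{LL} F. Ledrappier and S. Lim, \emph{Local limit theorem in negative curvature}, Duke Math. J. 170 (2021).
\bibitem{MY} I. Mineyev and G. Yu, \emph{The Baum--Connes conjecture for hyperbolic groups}, Invent. Math. 149 (2002).
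\bibitem{Pu} M. Puschnigg, \emph{The Kadison--Kaplansky conjecture for word-hyperbolic groups}, Invent. Math. 149 (2002).
\bibitem{RS} S. K. Rano and R. P. Sarkar, \emph{A theorem of Strichartz for multipliers on homogeneous trees}, arXiv:2402.10703.
\bibitem{Ro} J. Roe, \emph{A characterization of the sine function}, Math. Proc. Cambridge Philos. Soc. 87 (1980).
\bibitem{Sa} R. Sauer, \emph{Power series over the group ring of a free group and applications to Novikov--Shubin invariants}, in High-Dimensional Manifold Topology, World Scientific, 2003.
\bibitem{Ste} E. M. Stein, \emph{Singular Integrals and Differentiability Properties of Functions}, Princeton University Press, 1970.
\bibitem{St} R. S. Strichartz, \emph{Characterization of eigenfunctions of the Laplacian by boundedness conditions}, Trans. Amer. Math. Soc. 338 (1993).
\bibitem{Wo} W. Woess, \emph{Random Walks on Infinite Graphs and Groups}, Cambridge University Press, 2000.
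\end{thebibliography}

\end{document}
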